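\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cC}{\mathcal C}
\newcommand{\sX}{\mathsf X}\newcommand{\sY}{\mathsf Y}\newcommand{\sP}{\mathsf P}
\newcommand{\sD}{\mathsf D}\newcommand{\sC}{\mathsf C}\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathsf R}\newcommand{\sG}{\mathsf G}\newcommand{\sQ}{\mathsf Q}
\newcommand{\sff}{\mathsf f}\newcommand{\sk}{\mathsf k}\newcommand{\se}{\mathsf e}
\newcommand{\sm}{\mathsf m}\newcommand{\sz}{\mathsf z}\newcommand{\fe}{\mathfrak e}
\newcommand{\js}{\langle s\rangle}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\re}{Re}
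\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Second-Order Asymptotics for 2D Random Matching]
{Second-Order Asymptotics for the 2D Euclidean Random Matching Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the second term in the expected cost of random bipartite matching
on the flat two-torus, for every power $q\ge1$. For $q>1$, the factor $\log N$
in the leading-order formula of Armegioiu, Goldman, Grotto and Trevisan is
shifted by a constant $\gamma_q$. The difference $\gamma_q-\gamma_2$ is given
by an ODE, and all these costs have the same non-Gaussian fluctuations. For
$q=1$ the shift is $-\lambda\log\log N+O(1)$, with an explicit $\lambda>0$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{From the leading constant to the second term}
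Draw $X_1,\dots,X_N$ and $Y_1,\dots,Y_N$ independently from the uniform law on
$\T^2=\R^2/\Z^2$, and let $\mu_N,\nu_N$ be the two empirical measures. For
$q\ge1$, the best matching has cost per pair
\[
W_q^q(\mu_N,\nu_N)=\frac1N\min_\sigma\sum_i\operatorname{dist}(X_i,Y_{\sigma(i)})^q .
\]
Its order $(\log N/N)^{q/2}$ was found by Ajtai, Koml\'os and Tusn\'ady
\cite{AKT}. The constant for $q=2$ was predicted in \cite{CLPS} and obtained in
\cite{AST}. Building on \cite{AVT}, Armegioiu, Goldman, Grotto and Trevisan
\cite[Theorem 1.1]{AGGT} proved that, for every $q\ge1$,
\begin{equation}\label{first}
E\,W_q^q(\mu_N,\nu_N)=(\kappa_q+o(1))\Big(\frac{\log N}{2\pi N}\Big)^{q/2}
\end{equation}
for some $\kappa_q\in(0,\infty)$. The case $q=1$ was carried over to one sample
in the square in \cite{HWWM}. Neither result has a rate.

More is known for $q=2$. After the error bounds of \cite{AG,GHO}, Xu \cite{Xu}
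proved that $2\pi N\,EW_2^2-\log N$ has a limit $\gamma_2$. Xu also treats
costs whose Hessian is nondegenerate along the optimal map between the two
sampling laws. For equal laws, this excludes every power $q\ne2$.

We determine the second term for all $q$. Let $h=h_q$ be the smooth solution of
\begin{equation}\label{ode}
h'=s(q-1-h^2)+h(1-h^2)/s,\qquad h(0)=1,
\end{equation}
the equation that determines $\kappa_q$ in \cite{AGGT}, and put
\begin{gather*}
w=\frac{s^2(h^2-q+1)}h,\qquad \zeta=\frac{1-h}{1+h},\qquad
b=\frac{w}{4s^2h}\Big(w+(2-2h^2-w)\big(\zeta+\tfrac12\zeta^2\big)\Big),\\
\Phi(s)=s\exp\int_0^s\Big(\frac{h(t)^2-1}t+\frac{2(q-1)t}{h(t)}\Big)dt .
\end{gather*}

\begin{theorem}\label{main}
For every $q\in(1,\infty)$,
\[
E\,W_q^q(\mu_N,\nu_N)=\kappa_q\Big(\frac{\log N+\gamma_q+o(1)}{2\pi N}\Big)^{q/2},
\]
where
\begin{equation}\label{gamma}
\gamma_q=\gamma_2+\log\frac{(1+\sqrt{q-1})^2}{4\sqrt{q-1}}
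-\int_0^\infty\frac4{\Phi(s)}\int_0^s bh\Phi\,dt\,ds .
\end{equation}
For $q=1$, with $\lambda=\int_0^\infty bh\Phi\big/\int_0^\infty h\Phi\in(0,\infty)$,
\[
E\,W_1(\mu_N,\nu_N)=\kappa_1\Big(\frac{\log N-\lambda\log\log N+O(1)}{2\pi N}\Big)^{1/2}.
\]
\end{theorem}

\begin{theorem}\label{law}
Let $(Z_j)$ be independent standard normal variables. For every $q\in(1,\infty)$,
\[
2\pi N\kappa_q^{-2/q}\,W_q^2(\mu_N,\nu_N)-\log N-\gamma_q\ \Longrightarrow\
\sum_{j\in\Z^2\smallsetminus\{0\}}\frac{Z_j^2-1}{\pi|j|^2}.
\]
The difference of the left-hand sides for two exponents tends to zero in
probability.
\end{theorem}

Fluctuations of the quadratic cost are studied in \cite{FM}, and we claim no
novelty for $q=2$. We do not evaluate $\gamma_2$, and we do not prove that the
bounded third term for $q=1$ converges.

\subsection{A second corrector for the Monge--Amp\`ere flow}
We take from \cite{AGGT} the description of the optimal flux as a controlled
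martingale in logarithmic scale, with value function
\begin{equation}\label{MA}
u_\tau=\tfrac12\sqrt{\det D^2u},\qquad u(0,y)=|y|^q .
\end{equation}
We reveal the points through Gaussian perturbations of decreasing size, as in
stochastic localization \cite{El}. On each block of scales we add to the flux
a linear and a quadratic function of the new noise. The use of proxies built
scale by scale follows \cite{CMOW}. The resulting cost differs from the
prediction of \eqref{MA} at the rate
\begin{equation}\label{B}
B(\tau,y)=-\frac{u_\tau(\tau,y)}{2\pi\tau}\,b(s),\qquad s=|y|/\sqrt\tau .
\end{equation}
Under the law weighted by $u_\tau$, the variable $s$ is transient for $q>1$ and
positive recurrent for $q=1$. This is why the accumulated correction is a
constant in the first case and a multiple of $\log\log N$ in the second.

\subsection{Microscopic scales and the endpoint}
At our precision the smallest scales cannot be discarded. For $q>1$ we subtract
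a dual potential, as is done for distinct laws in \cite{Xu}. What remains is a
quadratic matching of two perturbed lattices, in a slowly varying random
metric. We reduce it to a cell problem, whose dependence on the metric follows
from the symmetries of the torus. For $q=1$ we stop the martingale where it
becomes too anisotropic, and finish with an explicit flux.

\subsection{Notation and Organization of the Paper}
A \emph{metric} is a positive symmetric matrix $A$ with $\det A=1$, and
$|\cdot|_A$ is the norm it induces on vectors, covectors and tensors. We write
$\js=(1+s^2)^{1/2}$, $p_r$ for the density of $\mathcal N(0,r^2I)$, and $u^*$
for the Legendre transform in $y$. The norm $\|\cdot\|_p$ averages over
probability and, for fields, over space. Constants may depend on $q$ and on the
order of a moment, but not on $N$ or on the scale. We fix a Lipschitz function
$\upsilon$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on
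$[1,\infty)$.

Section \ref{S2} constructs the martingales and expands one step. Section
\ref{S3} proves the theorems. Technical proofs are in Appendix \ref{App}.

\section{A Scale-by-Scale Expansion}\label{S2}

By convexity and exchangeability, for $N'\le N$,
\begin{equation}\label{mono}
W_q^q(\mu_N,\nu_N)\le E[W_q^q(\mu_{N'},\nu_{N'})\mid\mu_N,\nu_N].
\end{equation}
So it suffices to prove Theorem \ref{main} for $N=L^2$ with $L$ an integer.
Dilate the torus to $\T_L=\R^2/L\Z^2$, let $\mu,\nu$ be the counting measures
of the samples, and set
\[
\cC=N^{q/2}W_q^q(\mu_N,\nu_N),\qquad T=\frac{\log N}{2\pi}.
\]

Fix a small $\eps>0$ and the sequence $t_1=2$, $t_{j+1}=t_j+t_j^\eps$, whose
terms we call \emph{levels}. Let $\tau_1>\dots>\tau_{\bar n}=\bar\tau$ be
consecutive levels, with $\tau_1$ the largest below $T-T^\eps$. For $q>1$ we
take $\bar\tau\asymp T^\eta$, where $\eta=\eta(q)>0$ is small. For $q=1$,
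$\bar\tau$ is a large constant. Put
\[
K_n=\tau_n-\tau_{n+1},\quad r_n=e^{\pi\tau_n},\quad \bar r=r_{\bar n},\quad
\ell_n=(\log\tau_n)^2,\quad\Lambda_n=e^{\ell_n}.
\]
We drop $n$ when it is fixed, and then write $r'=r_{n+1}$. A quantity is
\emph{negligible} if it is $O(\tau^{-j})$ for every $j$. We write $O^*(t)$ for
$O(K^Ct)$ with $C$ absolute. We take $\eps$ so small that $K^C\le\tau^{1/10}$
for the finitely many such $C$ that occur.

Start from independent uniform points $X_i^1$. Obtain $X_i^{n+1}$ from $X_i^n$
by an independent Gaussian step of covariance $(r_n^2-r_{n+1}^2)I$, and $X_i$
from $X_i^{\bar n}$ by one of covariance $\bar r^2I$. Do the same for $Y_i$.
Let $\F_n$ be generated by the points of generations at most $n$, and
$E_n=E[\,\cdot\mid\F_n]$. Define $\rho_n^0=E_n\mu$, $\rho_n^1=E_n\nu$, and
\[
\xi_0=\rho_1^0-\rho_1^1,\qquad
\xi_n=(\rho_{n+1}^0-\rho_{n+1}^1)-(\rho_n^0-\rho_n^1),\qquad J_n=\nabla\Delta^{-1}\xi_n .
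\]

\subsection{Monge--Amp\`ere Flow}
Let $G$ solve $sG'=(h^2-1)G$ with $G\sim qs^{q-2}$ at infinity. Set
$\phi=(s^2+h)G/q$ and $u=\tau^{q/2}\phi(s)$. By \eqref{ode},
$s(\log hG)'=-w$ and $\phi'=sG$. Thus, in the radial and tangential frame,
\[
D^2u=dA,\qquad A=\operatorname{diag}(h,1/h),\qquad d=\tau^{q/2-1}hG=2u_\tau,
\]
so $u$ solves \eqref{MA}. For $q>1$ this is the solution in
\cite[Section 2.2]{AGGT}, and $u(1,0)=\kappa_q$. For $q=1$ we prove Theorem
\ref{main} with $u(1,0)$ in place of $\kappa_1$. The two then agree by
\eqref{first}.

Let $\cL=\frac14A^{-1}:D^2$. Differentiating \eqref{MA} shows that
$\cL-\partial_\tau$ annihilates $\nabla u$ and $u_\tau$. Hence, for $j=0,1$,
$(\cL-\partial_\tau)(u_\tau^jf(s))=\tau^{-1}u_\tau^j\cG_jf$, where
\[
\cG_0f=\frac{f''+(h^2/s+2hs)f'}{4h},\qquad
\cG_1f=\frac{f''+(h^2/s+2(q-1)s/h)f'}{4h}=\frac{(\Phi f')'}{4h\Phi}.
\]
Put $\lambda=0$ if $q>1$, and define $f_*$ by $f_*(0)=0$ and
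$\Phi f_*'=4\int_0^s(b-\lambda)h\Phi$. Then
\begin{equation}\label{corr}
(\cL-\partial_\tau)F_*=-2\pi B,\qquad F_*=u_\tau\,(f_*(s)-\lambda\log\tau).
\end{equation}

A \emph{test function} is a function $F=u_\tau^{a}\tau^{a'}f(s)$, where $f$ is
smooth and even and $(s\partial_s)^jf=O(\js^{a''})$ for all $j\ge0$. Its
\emph{size} is $\bar F=u_\tau^a\tau^{a'}\js^{a''}$. We allow a factor
$\log\tau$ in both. Set $\varrho=\sqrt\tau\js$ and $\delta=(h\varrho^2)^{-1/2}$.

\begin{lemma}\label{flow}
For $q>1$, $h=\sqrt{q-1}+O(s^{-2})$ and $G=qs^{q-2}(1+O(s^{-2}))$ at infinity,
$\delta\asymp1/\varrho$, and $f_*(\infty)$ is finite. For $q=1$, $s^2h\to3$,
$1-|\nabla u|\asymp\js^{-4}$, $\delta\asymp\tau^{-1/2}$, and
$0<\lambda<\infty$. In both cases $f_*$ is smooth and even,
$(s\partial_s)^jf_*$ is bounded for $j\ge1$, and
\begin{equation}\label{der}
|\partial_\tau^jD^ku|_A\le Cd\,\delta^{2j+k-2}\quad(2j+k\ge2),\qquad
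|\partial_\tau^jD^kF|_A\le C\bar F\tau^{-j-k/2}
\end{equation}
for every test function $F$. Moreover $d$, $\delta$, $\varrho$ and $|\cdot|_A$
change by bounded factors when $|\tau'-\tau|\le\tau/2$ and $|y'-y|_A\le c/\delta$.
\end{lemma}

\subsection{Correctors on a block of scales}
Partition $\T_L$ into equal squares $Q$ of side comparable to $\sqrt r$. With
$\#Q$ the number of points $X_i^n$, or of points $Y_i^n$, in $Q$, set
\[
\Gamma_n(x)=\max\frac{|\#Q-|Q||}{r^{3/4}(1+\operatorname{dist}(x,Q)/r^2)},
\]
the maximum being over all squares and both samples. Call $x$ \emph{regular}
if $\Gamma_n(x)\le1$. Then the conditional intensity of the next generation at
$x'$ is $1+O(r^{-1/4}(1+|x-x'|/r^2))$. Bernstein's inequality and a union
bound therefore give
\begin{equation}\label{reg}
E[\Gamma_n(x)^p;\,\Gamma_n(x)>\tfrac12]\le Ce^{-c\sqrt{r_n}},
\end{equation}
both unconditionally and given $\F_{n-1}$ on $\{\Gamma_{n-1}(x)\le1\}$.

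Let $\Pi_t$ be a smooth radial Fourier multiplier, a function of $r|k|/t$ that
increases from $0$ at $r|k|\le t$ to $1$ at $r|k|\ge2t$. The effective part of
$\xi=\xi_n$, and its coarse and fine ends, are
\begin{gather*}
\tilde\xi=(\Pi_{1/\Lambda}-\Pi_{\Lambda r/r'})\xi,\\
\xi^-=(\Pi_{1/\Lambda}-\Pi_{\Lambda^3})\xi,\qquad
\xi^+=(\Pi_{\Lambda^{-3}r/r'}-\Pi_{\Lambda r/r'})\xi .
\end{gather*}
For a constant metric $A$ and a symmetric cubic form $\sC$, define the first
and second correctors, with mean-zero potentials, by
\begin{gather*}
H=A^{-1}\nabla\varphi=\nabla\Delta^{-1}\tilde\xi+\nabla^\perp\psi,\qquad
\sff=\tfrac12\sC[H,H,\cdot],\\
\Pi_{\Lambda^3}\sff=\nabla\hat\varphi-A\hat H,\qquad \hat H=\nabla^\perp\hat\psi .
\end{gather*}
Define $H^\pm,\varphi^-,\psi^-$ likewise from $\xi^\pm$. In the \emph{Gaussian
model}, $\xi$ is replaced by the stationary Gaussian field on $\R^2$ with
spectral density $2(e^{-r'^2|k|^2}-e^{-r^2|k|^2})$.

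\begin{lemma}\label{block}
Restrict $|A|$ to be at most a fixed power of $\tau$, and $|\sC|_A\le1$. There
is an $\F_{n+1}$-measurable $\chi\colon\T_L\to[0,1]$, with
$|\nabla\chi|\le C/(\Lambda^2r)$, such that the following hold.
\begin{enumerate}
\item Where $\chi>0$, the fields $H,H^\pm,\hat H,\nabla\hat\varphi$ have
$A$-norm $O^*(1)$ and gradient at most $\tau^C\Lambda/r'$. There also
\[
|\varphi^-|+|\psi^-|\le\tau^C\Lambda r,\qquad
|\varphi-\varphi^-|+|\psi-\psi^-|+|\hat\varphi|+|\hat\psi|\le\tau^C\Lambda^{-3}r .
\]
The same bounds hold for derivatives with respect to $A$ in directions of unit
$A$-norm.
\item At a regular point, $P(\chi<1\mid\F_n)\le K^{-K}$, and
$J_n-\chi\nabla\Delta^{-1}\tilde\xi$ is negligible in every conditional $L^p$.
At any point, its conditional $L^p$ norm is at most $C\tau^C(1+\Gamma_n)$.
\item At a regular point, consider a conditional joint moment of fixed order
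of the fields in (1), their potentials divided by $r$, and $r\xi$, with or
without factors $\chi$. It equals its value in the Gaussian model, where
$\chi=1$, up to $O(e^{-K})$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{gauss}
Consider the Gaussian model with $A=\operatorname{diag}(h,1/h)$ and
$|A|\le\tau^C$. Apply $A^{1/2}$ to points and vectors, so that the metric
becomes Euclidean, and identify $\R^2$ with $\mathbb C$. Suppose that
$\sC[v,v,v]=\alpha\re v^3+3\beta|v|^2\re v$. Let $\sff_0=\sff-E\sff$ and let
$\mathbb P$ be the Leray projection. Then $E\,H\otimes H-\frac K2I$ is
negligible, $E|(1-\Pi_{\Lambda^3})\sff_0|^2\le C\ell^2|\sC|^2$, and
\[
E|\mathbb P\sff_0|^2=\frac{K^2}4(\alpha^2+\beta^2)
+\frac K{2\pi}\Big(\beta^2-\alpha\beta\big(\zeta+\tfrac12\zeta^2\big)\Big)+O(\ell|\sC|^2).
\]
\end{lemma}

\subsection{The primal and dual chains}
An argument $y$ in a corrector means that $A=A(\tau,y)$ and
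$\sC=D^3u(\tau,y)/d(\tau,y)$. The coarse end of the block needs a more slowly
varying coefficient than the rest, so we give it a separate argument $z$:
\begin{gather*}
\Psi=(\psi-\psi^-+\hat\psi)(y)+\psi^-(z),\qquad
\Theta=d(y)(\varphi-\varphi^-+\hat\varphi)(y)+d(z)\varphi^-(z),\\
\sD=\nabla\Delta^{-1}\tilde\xi+\nabla_x^\perp\Psi,\qquad \sD^*=\nabla_x\Theta .
\end{gather*}
Given fields $\sX_n,\sY_n$, let $\Psi_n,\Theta_n,\sD_n,\sD_n^*$ be these four
quantities at $y=\sX_n(x)$, $z=\sY_n(x)$, multiplied by $\chi(x)$. The
\emph{primal chain} and the \emph{dual chain} are defined, respectively, by
\[
\sX_{n+1}=\sX_n+\sD_n\qquad\text{and}\qquad
\sP_{n+1}=\sP_n+\sD_n^*,\quad\sP_n=\nabla u(\tau_n,\sX_n).
\]
In both, $\sY_1=0$ and $\sY_{n+1}=\sX_n+\chi\,(H-H^+)(\sX_n)$.

Let $\tilde J_0=J_0$ if $\sup(|J_0|+r_1|\nabla J_0|)\le T^{3\eps}$, and
$\tilde J_0=0$ otherwise. The second case has negligible probability, by the
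supremum estimate in the proof of Lemma \ref{block}. The primal chain starts
at $\sX_1=\tilde J_0$. The dual chain starts at
$\sP_1=d(\tau_1,0)\tilde J_0=:\nabla\Theta_0$, so that
$\sX_1=\tilde J_0+O^*(1/T)$. By Taylor expansion, the spatial averages of
$u(\tau_1,\tilde J_0)$ and of $\sP_1\cdot J_0-u^*(\tau_1,\sP_1)$ both equal
\begin{equation}\label{start}
u(T,0)+u_\tau(T,0)\big(\sQ+o_{L^1}(1)\big),\qquad \sQ=\fint|J_0|^2-(T-\tau_1).
\end{equation}

Let $\mathsf a_j=\sqrt{N/2}\,(\hat\mu_N-\hat\nu_N)(2\pi j)$, and define
$\mathsf a_j^1$ likewise from the first generation. Parseval's identity gives
\[
2\pi\fint|J_0|^2=\sum_{j\ne0}\frac{|\mathsf a_j^1|^2}{\pi|j|^2}e^{-(2\pi|j|r_1/L)^2}.
\]
The $|\mathsf a_j^1|^2$ have mean one and covariances
$\mathbf 1_{j=\pm j'}+O(1/N)$. Also $\mathsf a_j^1-\mathsf a_j\to0$ in $L^2$ for
fixed $j$. Hence, for an absolute constant $c_0$ and every fixed $j_0$,
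\begin{equation}\label{Q}
2\pi\sQ=c_0+\sum_{0<|j|\le j_0}\frac{|\mathsf a_j|^2-1}{\pi|j|^2}+O_{L^1}(1/j_0)+o_{L^1}(1).
\end{equation}

Write $F_n=F(\tau_n,\sX_n)$, $u_n^*=u^*(\tau_n,\sP_n)$ and
$\sz_n=1+|\sX_n-\sY_n|_{A_n}$.

\begin{proposition}\label{step}
As long as $|\sX_n|$ stays below a fixed power of $\tau_n$, both chains are
well defined, $\nabla\Theta_n-\sD_n^*$ is uniformly negligible, and
\begin{equation}\label{sure}
|\nabla\sX_n|\le\Lambda^2/r,\qquad|\nabla\sY_n|\le\Lambda^{-2}/r,\qquad
\sz_n+|\sX_{n+1}-\sX_n|_A=O^*(1).
\end{equation}
At regular points, $\sD_n-J_n-\nabla^\perp\Psi_n$ is negligible in every
conditional $L^p$, $E_n\sz_{n+1}^p\le C\ell^p$, and every test function satisfies
\begin{equation}\label{ito}
E_nF_{n+1}=F_n+K\big((\cL-\partial_\tau)F\big)_n+O^*(\bar F_n\tau^{-3/2}).
\end{equation}
At such points, for the primal and the dual chain respectively,
\begin{align}
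E_nu_{n+1}&=u_n+KB_n+O(d\delta^2\ell^2\sz_n^2),\label{prim}\\
-E_n[\Theta_n\xi_n]&=E_nu_{n+1}^*-u_n^*+KB_n+O(d\delta^2\ell^2\sz_n^2).\label{dual}
\end{align}
For the dual chain, $\se_n=\sX_{n+1}-\sX_n-\sD_n$ satisfies there
\begin{equation}\label{en}
E_n|\se_n|_A^p\le C(\delta\ell\sz_n)^p,\qquad|E_n\se_n|_A\le C\sqrt K\delta^2\ell\sz_n .
\end{equation}
\end{proposition}

\begin{proof}
Fix $x$, and let $y=\sX_n(x)$, $z=\sY_n(x)$ and $\Pi=\Pi_{\Lambda^3}$. Apply
$A^{1/2}$ to points and vectors and divide $u$ by the number $d(\tau,y)$. This
preserves divergences and the equation in \eqref{MA}, and makes
$D^2u(\tau,y)=I$. Then
\[
\sD=H+\hat H+V,\qquad\sD^*=H+\hat H+\Pi\sff+V^*,
\]
where $V=H^-(z)-H^-(y)$ is solenoidal and $V^*$ is the corresponding difference
of $d\nabla\varphi^-$.

\emph{Deterministic bounds.} We argue by induction on $n$. Where $\chi>0$,
Lemma \ref{block}(1) and \eqref{der} give $H=O^*(1)$ and
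$\hat H,\Pi\sff,V,V^*=O^*(\delta)$. The inverse function theorem defines the
dual step, with $\se_n=O^*(\delta)$. In both chains
$\sX_{n+1}-\sY_{n+1}=\chi H^++O^*(\delta)$. The chain rule gives
$|\nabla\sX_{n+1}|\le\tau^C\Lambda/r'$. For $\sY_{n+1}$ the bound is
$\tau^C\Lambda^{-3}/r'$, because $H-H^+$ has frequencies below
$2\Lambda^{-3}/r'$; this bound is included in the construction of $\chi$. This
proves \eqref{sure}. When $\Theta_n$ or $\Psi_n$ is differentiated, each term
containing $\nabla\chi$, $\nabla\sX_n$ or $\nabla\sY_n$ is at most
$\tau^C/\Lambda$. With Lemma \ref{block}(2), this gives both negligibility
claims.

\emph{The primal step.} By Lemma \ref{block}(3) we may compute moments in the
Gaussian model. The bands $\xi^\pm$ have logarithmic width $O(\ell)$, so
\[
\|H^+\|_p\le C\ell,\qquad\|V\|_p+\|V^*\|_p\le C\delta\ell\sz_n .
\]
The first bound controls $\sz_{n+1}$. Up to $O^*(\delta^3)$, Taylor's formula gives
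\begin{align*}
u(\tau-K,y+\sD)-u={}&(\nabla u-K\nabla u_\tau)\cdot\sD+\tfrac12(|\sD|^2-K)
+\tfrac16\sC[H^3]+\sff\cdot(\hat H+V)\\
&+\tfrac1{24}D^4u[H^4]-\tfrac K2D^2u_\tau[H^2]+\tfrac{K^2}2u_{\tau\tau}.
\end{align*}
Here $E\sD=0$, terms odd in the noise have mean zero, and the gradient $H$ is
orthogonal to the solenoidal field $V$.

In the radial frame, $\sC_{111}=\alpha+3\beta=h^{-1/2}\partial_{|y|}\log(h^2G)$
and $\sC_{122}=\beta-\alpha=h^{-1/2}\partial_{|y|}\log G$, while
$\sC_{112}=\sC_{222}=0$. Thus
\begin{equation}\label{ab}
\beta=-\frac w{2|y|\sqrt h},\qquad\alpha=\frac{2-2h^2-w}{2|y|\sqrt h},
\end{equation}
with $|y|$ the original length. Differentiating \eqref{MA} gives
$u_{\tau\tau}=\frac14\Delta u_\tau$ and
\[
\Delta u_\tau=\tfrac14\Delta^2u-\tfrac14|\sC|^2+\tfrac18|\tr\sC|^2
=\tfrac14\Delta^2u-\alpha^2-\beta^2 .
\]
So the second line of the Taylor expansion has mean
$\frac{K^2}8(\alpha^2+\beta^2)$. Since $\hat H=-\Pi\mathbb P\sff_0$, the first
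line has mean
\[
\tfrac12E|V|^2-\tfrac12E|\mathbb P\sff_0|^2+\tfrac12E|(1-\Pi)\mathbb P\sff_0|^2 .
\]
By Lemma \ref{gauss} the terms in $K^2$ cancel. By \eqref{ab} the term in $K$
is $KB$. This proves \eqref{prim}.

\emph{The dual step.} Let $\sm=\nabla u(\tau-K,y+\sD)-\nabla u(\tau,y)-\sD^*$.
Since $E\sff=K\nabla u_\tau$ up to a negligible error,
\[
\sm=V-V^*+(1-\Pi)\sff_0+\sC[H,V,\cdot]+\mathsf o+O^*(\delta^3),
\]
where $\mathsf o=O^*(\delta^2)$ is odd in the noise. By hypercontractivity and
Lemma \ref{gauss}, $\sm$ obeys both bounds in \eqref{en}. So does
$\se_n=-\sm+\sC[H,\sm,\cdot]+O^*(\delta^3)$. Next,
\[
u_{n+1}^*=\sP_{n+1}\cdot(y+\sD)-u(\tau-K,y+\sD)+O(|\sm|^2).
\]
Stationarity gives $E\,\sD^*\cdot\sD=-E\,\Theta\tilde\xi$. We may replace
$\tilde\xi$ by $\xi$, since $\|\xi-\tilde\xi\|_2\le C/(\Lambda^2r)$. Hence
\eqref{dual} follows from the primal computation.

Finally, in both chains the increment is $O^*(1)$, has mean $O^*(\delta^2)$,
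and has second moment $\frac K2I+O^*(\delta)$. Taylor's formula gives \eqref{ito}.
\end{proof}

Both error terms are summable over the levels, because $K_n\asymp\tau_n^\eps$:
\begin{equation}\label{sum}
\sum_n\big(\ell_n^4/\tau_n+O^*(\tau_n^{-3/2}\log\tau_n)\big)\le C\bar\tau^{-\eps/2}.
\end{equation}

\section{2D Random Bipartite Matching}\label{S3}

A \emph{plan} between random measures $\sigma,\sigma'$ of mass $L^2$ is a
random pair $(x,v)\in\T_L\times\R^2$ such that, given all other randomness,
$x$ has law $\sigma/L^2$ and $x+v$ has law $\sigma'/L^2$. Thus
$E\cC=\inf E|v|^q$ over plans between $\mu$ and $\nu$. We write
$\cW_p(\sigma,\sigma')=\inf\|v\|_p$.

\subsection{Replacement by perturbed lattices}
The \emph{perturbed lattices at level} $\tau$ are
$\mu'=\sum_z\delta_{z+rZ_z}$ and $\nu'=\sum_z\delta_{z+rZ_z'}$. Here
$z\in\Z^2/L\Z^2$, $r=e^{\pi\tau}$, and the $Z_z,Z_z'$ are independent standard
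Gaussian vectors. Their common intensity is $\Z^2$-periodic and equals
$1+O(e^{-r})$. Let $\sk=\nabla\Delta^{-1}p_1$ on $\T_L$, with the mean of $p_1$
removed.

\begin{lemma}\label{flux}
Let $p\ge2$.
\begin{enumerate}
\item On $\T_L$ or on a square, let $\sigma\ge t\,dx$ and
$\nabla\cdot F=\sigma-\sigma'$, with no flux through the boundary. Then
$W_p^p(\sigma,\sigma')\le p^pt^{1-p}\int|F|^p$. In particular
$\cW_p(\sigma,dx)\le C(1+\|\sk*\sigma\|_p)$ for every $\sigma$ of mass $L^2$.
\item Let $\sigma=\sum_z\delta_{U_z}$, with independent points indexed by a
unit square lattice in $\T_L$. If $E\sigma\le C\,dx$ and $E|U_z-z|^4\le Cr^4$,
then $\|\sk*(\sigma-E\sigma)\|_p\le C\sqrt{\log r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the inequality of \cite{Pe,Le}: apply the Benamou--Brenier formula
to the path $\sigma'+(1-\theta)^p(\sigma-\sigma')$, $0\le\theta\le1$. For (2),
use $|\nabla^j\sk(x)|\le C(1+|x|)^{-1-j}$. The variance of $\sk(x-U_z)$ is at
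most $Cr^4|x-z|^{-4}$, which has bounded sum over $|x-z|\ge r^2$. The other
points have total second moment at most $C+C\int_{|y|\le r^2}|\sk|^2$. Now apply
Bernstein's inequality.
\end{proof}

\begin{proposition}\label{shift}
Let $r=e^{\pi\tau}\le\sqrt L$. Let $\mu,\nu$ be obtained from two
$\cG$-measurable configurations of $L^2$ points by independent
$\mathcal N(0,r^2I)$ steps, and let $\rho^0,\rho^1$ be their means given $\cG$.
Assume that $\|\sk*\sigma\|_p\le C\tau^C$ for all four configurations $\sigma$
and all $p$. Let $H$ be a $\cG$-measurable Lipschitz field such that, for all $p$,
\[
\|H\|_p\le C\tau^C,\qquad\|\nabla H\|_p\le Cr^{-1/2},\qquad
\nabla\cdot(H+H')=\rho^0-\rho^1,
\]
with $\|H'\|_p$ negligible.

Then there are perturbed lattices $\mu',\nu'$ at level $\tau$, independent of
$\cG$, with the following property. Every plan $(x,v)$ between $\mu,\nu$ can be
coupled with a plan $(x',v')$ between $\mu',\nu'$, and conversely, so that
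$\|x-x'\|_p\le C\tau^C$ and
\[
|v-v'-H(x')|\le r^{-1/4}|v'+H(x')|+\se ,
\]
with $\|\se\|_p$ negligible. Here $p<\infty$ may be prescribed arbitrarily.
\end{proposition}

\begin{proof}
Put $H^0=\nabla\Delta^{-1}(1-\rho^0)$ and $H^1=H^0+H$. Both obey the bounds
assumed for $H$. It suffices to construct $\mu'$ with
$\cW_p(\mu,(\mathrm{id}+H^0)_\#\mu')$ negligible, and likewise $\nu'$ with
$H^1$. Indeed, gluing plans then gives $v=v'+H(x')+H^1(x'+v')-H^1(x')$ up to a
negligible error. The increment of $H^1$ is at most $C|v'|$ times the sum of the
maximal functions of $|\nabla H^1|$ at the two endpoints. That sum exceeds
$r^{-1/3}$ with negligible probability.

Partition $\T_L$ into squares of side $l\asymp r^{1/4}$. On each square, let
$\bar H$ be the average of $H^0$, or zero if that average exceeds $\sqrt l$.
Then $\bar H-H^0$ is negligible in every $L^p$.

By Lemma \ref{flux}(1), we can label the initial points of $\mu$ as $x_z$, so
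that $|x_z-z|$ has mean square at most $C\tau^C$. Let $U_z'=z+rZ_z$ and
$U_z=U_z'+\bar H(U_z')$. Given $\cG$, the laws of $U_z$ and of the point of
$\mu$ issued from $x_z$ are at total variation distance at most
$C(l^{-1/2}+|x_z-z|/r)$. Couple them maximally, independently over $z$. Then
$\mu$ and $\hat\mu=\sum\delta_{U_z}$ agree except for submeasures
$\sigma,\hat\sigma$ of expected mass at most $r^{-c}L^2$.

We claim that $p_1*(\mu-\hat\mu)$ is the divergence of a field that is
negligible in every $L^p$. For the conditional mean, note that
\[
(\mathrm{id}+\bar H)_\#dx=1-\nabla\cdot j,\qquad
j=\int_0^1(\mathrm{id}+\theta\bar H)_\#(\bar H\,dx)\,d\theta .
\]
The field $j$ equals $\bar H$ except within $\sqrt l$ of the edges of the
squares, and it is bounded by the sum of the neighbouring values of $|\bar H|$.
So $j-H^0$ is negligible. For the centred part, use its convolution with
$\sk$. Its $L^p$ norms are at most $C\tau^C$, by the hypothesis and Lemma
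\ref{flux}(2). Its $L^2$ norm is at most $r^{-c}$, by independence and the
bound $\int|\sk(\cdot-y)-\sk|^2\le C\log(2+|y|)$. Interpolation proves the claim.

Now use a small part of the mass as a reservoir, as in \cite{GT}. Leave a
fraction $1-t$ of each common atom in place. Move $t\mu$ and $t\hat\mu$ to
$t\,dx$, convolve the rest with $p_1$, and apply Lemma \ref{flux}(1). This gives
\[
\cW_p^p(\mu,\hat\mu)\le Ct\tau^C+Cr^{-c}+t^{1-p}\cdot(\text{negligible}).
\]
Take $t=\tau^{-j}$ with $j$ arbitrary.
\end{proof}

For $q>1$ we apply this at level $\bar\tau$ with $\cG=\F_{\bar n}$. The
hypothesis on $\sk$ holds there, with bound $C\sqrt T$, by Bernstein's
inequality. We also use the following remark. Suppose that $\sP,\Theta$ are
$\cG$-measurable, $|\sP|\le T^C$, $|\nabla\sP|\le\bar r^{-1/2}$, and
$\nabla\Theta-\sP$ is uniformly negligible. Then every plan between the lattices
with $E|v|^{q\wedge2}\le T^C$ satisfies
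\begin{equation}\label{lin}
E\,\sP(x)\cdot v\ \text{ is negligible.}
\end{equation}
Indeed, $E[\Theta(x+v)-\Theta(x)]=0$. The difference from $\sP(x)\cdot v$ is at
most $T^C\min(|v|,\bar r^{-1/2}|v|^2)$ plus a negligible multiple of $|v|$.

\subsection{The quadratic problem at small scales}
Let $q>1$, $M=\bar\tau^{10}$, and fix $m\ge4$. Call a random weight $a(x)$ and
a random metric $A(x)$ \emph{admissible} if they are independent of the
lattices and
\[
T^{-C}\le a\le T^C,\qquad\|a\|_{1+c}\le C,\qquad|A|\le C,\qquad
|\nabla a|+|\nabla A|\le\bar r^{-10}.
\]
Let $\cV^\pm(\tau)=\inf Ec^\pm(x,v)$ over plans between the lattices at level
$\tau$, where
\[
c^-=\tfrac a2\min(|v|_A^2,M|v|_A,\bar r^2),\qquad c^+=\tfrac a2|v|_A^2+(|v|_A/M)^m .
\]
Lemma \ref{flux} and H\"older's inequality give $\cV^-\le\cV^+\le C\tau$ for
$\tau\le\bar\tau$. For $0<t<1$,
\begin{equation}\label{tri}
\begin{gathered}
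c^\pm(x,v')\le(1+Ct)c^\pm(x,v)+Ct^{-m}(a\se^2+\se^m)
\quad\text{if }|v'|_A\le(1+t)|v|_A+\se,\\
|c^\pm(x,v)-c^\pm(x',v)|\le\bar r^{-1}\big(1+c^\pm(x,v)+|x-x'|^2\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{cell}
For each fixed $\tau$ there is a continuous function $e(\cdot,\tau)$ such that
$\cV^\pm(\tau)=E\fint a\,e(A,\tau)+o(1)$ as $N\to\infty$. If $\Z^2$ is replaced
by a rotated lattice $O\Z^2\supset L\Z^2$, the same holds with $e(O^\top AO,\tau)$.
\end{lemma}

\begin{proposition}\label{micro}
There is an absolute constant $\fe_0$ such that, for admissible $a$ and $A$,
\[
\cV^\pm(\bar\tau)=E\fint a\Big(\frac{\bar\tau}2+\fe(A)\Big)+o(1),\qquad
\fe(A)=\fe_0+\frac1{4\pi}\log\frac{2+\tr A}4 .
\]
\end{proposition}

\begin{proof}
\emph{One block.} Split the Gaussian steps at a large level $\tau\le\bar\tau$
into steps of variances $r^2-r'^2$ and $r'^2$. Lemma \ref{block} applies to the
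first of them, since every point is regular for the configuration $\Z^2$. Let
\[
\sH(x)=\chi H(A(x);x),\qquad\Theta(x)=a(x)\chi\,\varphi(A(x);x).
\]
Then $|\sH|\le\tau$, and $\sH$ satisfies the hypotheses of Proposition
\ref{shift} at level $\tau-K$. Lemma \ref{block}(1) and the slow variation of
$a$ and $A$ give
\begin{gather*}
|\Theta(x+v)-\Theta(x)-aA\sH(x)\cdot v|\le a\tau^{-10}(1+|v|^2),\\
|\Theta(x+v)-\Theta(x)|\le Ca\min(\tau|v|,\bar r^{7/4}).
\end{gather*}
Consequently
\[
\pm\Big[c^\pm(x,v+\sH)-c^\pm(x,v)-\tfrac a2|\sH|_A^2-\Theta(x+v)+\Theta(x)\Big]
\le C\tau^{-5}\big(1+a+c^\pm(x,v)\big).
\]
For the quadratic part of $c^+$, and for $c^-$ when $|v|_A\le M/2$, this follows
by expanding the square. For the $m$-th power, use
$|v+\sH|_A^m\le(1+t)|v|_A^m+Ct^{-m}|\sH|^m$ with $t=\tau^{-5}$. For $c^-$ when
$|v|_A>M/2$, the bracket is $O(\tau/M)\,c^-(x,v)$.

The increment of $\Theta$ has mean zero under any plan between the new
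lattices. By Lemmas \ref{block}(3) and \ref{gauss}, $|\sH|_A^2$ has conditional
mean $K$ up to a negligible error. Proposition \ref{shift} and \eqref{tri}
therefore yield
\[
\pm\Big[\cV^\pm(\tau)-\cV^\pm(\tau-K)-\frac K2E\fint a\Big]\le C\tau^{-4}.
\]

\emph{Iteration.} Sum these inequalities down to a fixed level $\tau$. Lemma
\ref{cell} and $\cV^-\le\cV^+$ give
\[
\cV^\pm(\bar\tau)=E\fint a\Big(\frac{\bar\tau-\tau}2+e(A,\tau)\Big)+O(1/\tau)+o(1).
\]
With $a=1$ and $A$ constant, this shows that $e(A,\tau)-\tau/2$ converges
along the levels, locally uniformly, to a continuous function $\fe(A)$. The
first formula follows.

\emph{Dependence on the metric.} Let $O$ be a rational rotation. Apply
Proposition \ref{shift} to the configuration $O\Z^2$ with $H=0$, and then Lemma
\ref{cell}. This gives $\fe(O^\top AO)=\fe(A)$. By continuity, $\fe$ is
invariant under $SO(2)$.

Next match the uniform samples $\mu,\nu$ with the constant cost
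$\frac12|v|_A^2$. Take $H=A^{-1}\nabla\Theta$ with
$\nabla\cdot H=\rho_{\bar n}^0-\rho_{\bar n}^1$. Replace $H$ and $\Theta$ by
zero on the event $\sup(|H|+\bar r|\nabla H|)>T^2$, whose probability is
negligible. By Proposition \ref{shift} and \eqref{lin}, the expected cost per
pair is
\[
\frac1{L^2}\sum_{k\in\frac{2\pi}L\Z^2\smallsetminus\{0\}}
\frac{e^{-\bar r^2|k|^2}}{k\cdot A^{-1}k}+\frac{\bar\tau}2+\fe(A)+o(1).
\]
This cost is invariant under $A\mapsto U^\top AU$ for $U\in SL_2(\Z)$. So is
the sum, once $|k|^2$ is replaced by $k\cdot A^{-1}k$ in the exponent. The
original sum minus the modified one tends to
\[
\int_{\R^2}\frac{e^{-|k|^2}-e^{-k\cdot A^{-1}k}}{k\cdot A^{-1}k}\frac{dk}{4\pi^2}
=-\frac1{4\pi}\fint_{S^1}\log|\omega|_A^2\,d\omega=-\frac1{4\pi}\log\frac{2+\tr A}4 .
\]
Thus $\fe(A)-\frac1{4\pi}\log\frac{2+\tr A}4$ is invariant under $SL_2(\Z)$ and
$SO(2)$. Since $SO(2)$ is a maximal closed subgroup of $SL_2(\R)$, this
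function is constant.
\end{proof}

\subsection{Conclusion for $q>1$}
Run the dual chain down to $\bar\tau$. By \eqref{sure}, $|\sX_n|\le T^2$, so
Proposition \ref{step} applies throughout. By \eqref{reg}, irregular points
contribute negligibly to every expectation below. Put $c_q=|\cdot|^q$ and
\[
\sH=\tilde J_0+\sum_{n\ge1}\sD_n,\quad\Theta=\sum_{n\ge0}\Theta_n,\quad
\sP=\sP_{\bar n}=\nabla c_q(\bar\sX),\quad\sR=\bar\sX-\sH,
\]
where the third identity defines $\bar\sX$.

\begin{lemma}\label{lyap}
There is $c>0$, independent of $\eta$, such that along the chain
\begin{gather*}
Eu_\tau=(1+o(1))u_\tau(T,0),\qquad\|u_\tau\|_{1+c}\le CT^{q/2-1},\qquad
\|\sR\|_p\le C\bar\tau T^{-c/p},\\
E\,u_\tau^j\js^{-1}\le CT^{j(q/2-1)}(\tau_n/T)^c\qquad(j=0,1).
\end{gather*}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{ito} and \eqref{sum}. For large $S$,
$\cG_j\log(S+s^2)$ is bounded below by a positive constant. Hence
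$f=(S+s^2)^{-t}$ satisfies $\cG_jf\le-cf$ for small $t>0$. Applying \eqref{ito}
to $u_\tau^j\tau^{-c}f$ gives the last claim.

For $q\ge2$, the second claim follows from $\|\varrho\|_p\le C\sqrt T$, which is
\eqref{ito} for $\varrho^p$ and induction on even $p$. For $q<2$, use the last
claim and
\[
(\cL-\partial_\tau)u_\tau^{1+c}\le Cu_\tau^{1+c}\varrho^{-2}
\le C\tau^{-1-c(1-q/2)}u_\tau\js^{-2}.
\]

Finally, $|\bar\sX-\sX_{\bar n}|\le C\bar\tau/\varrho$ by Lemma \ref{flow}, and
$\sX_{\bar n}-\sH=\sum\se_n+O^*(1/T)$. The last claim gives
$\|\delta_n\|_p\le C\tau_n^{-1/2}(\tau_n/T)^{c/p}$. By \eqref{en}, both
$\sum\|\se_n\|_p^2$ and $\sum\|E_n\se_n\|_p$ are at most
\[
C\sum_n\sqrt{K_n}\,\ell_n^4\,\tau_n^{-1}(\tau_n/T)^{c/2p}\le CT^{-c'/p}.
\]
Burkholder's inequality concludes the proof, after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $q>1$ and of Theorem \ref{law}]
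We prove the lower bound for a smaller cost, which will give concentration.
Let $\tilde c_q=c_q$ for $q\le2$ and $\tilde c_q=\min(|v|^q,T^{3(q-2)}|v|^2)$
for $q>2$. Let $\tilde\cC\le\cC$ be the corresponding matching cost.

\emph{Splitting the cost.} By Proposition \ref{shift}, $E\cC$ equals, up to a
negligible error, the infimum of $Ec_q(\sH(x)+v)$ over plans between the lattices
at level $\bar\tau$. With
$\mathsf b(x,v)=c_q(\bar\sX+v)-c_q(\bar\sX)-\sP\cdot v$,
\begin{equation}\label{split}
c_q(\sH+v)=\sP\cdot\sH-c_q^*(\sP)+\sP\cdot v+\mathsf b(x,v-\sR).
\end{equation}
The same holds for $\tilde\cC$, with $\tilde c_q(\bar\sX+v)$ in the definition
of $\mathsf b$. All plans used below are nearly optimal for $c_q$, $\tilde c_q$
or $c^+$. So they satisfy $E|v|\le CT^2$ and \eqref{lin}.

\emph{Small scales.} Choose a level $\tau_*\in[20\bar\tau,21\bar\tau]$, and
mark with a star the quantities evaluated there. By \eqref{sure} and Lemma
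\ref{lyap}, $a=T^{1-q/2}d_*$ and $A=A_*$ are admissible, and
$|\bar\sX-\sX_*|\le\bar\tau^2$. Put
$\mathsf g=T^{1-q/2}\varrho_*^{q-3}\le Ca\js^{-1}$. By interpolation,
$\|\mathsf g\|_{1+c/2}\le T^{-c'}$. Here and below, $c'>0$ and $C_q$ depend on
$q$ but not on $\eta\le\frac12$.

Lemma \ref{flow} gives
\[
T^{1-q/2}\,\mathsf b(x,v)\le\tfrac a2|v|_A^2+C\mathsf g\,(\bar\tau^2+|v|)^{q+3}.
\]
This is Taylor's formula when $\bar\tau^2+|v|\le\varrho_*/4$, and it is
immediate otherwise. Fix $m$ with $m/(m-q-3)\le1+c/2$. By Young's inequality,
the right side is at most $c^+(x,v)$ plus a function of $x$ with mean at most
$\bar\tau^{C_q}T^{-c'}$.

Conversely, if $|\sX_*|\ge M^2/2$ and $|v|_A\le M$, then
$T^{1-q/2}\mathsf b\ge(1-C/M)\frac a2|v|_A^2$. By convexity,
$T^{1-q/2}\mathsf b\ge(1-C/M)c^-$ for all $v$. This survives the passage to
$\tilde c_q$, which only affects $|v|\ge T^3/2$. To cover all $x$, define $c^-$
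with the admissible weight $a^-=a(1-\upsilon(|\sX_*|/M^2))+T^{-3}$. The term
$T^{-3}$ adds at most $CT^{-3}ME|v|=o(1)$, and
$E|a-a^-|\le\bar\tau^{C_q}T^{-c'}$.

Remove $\sR$ by \eqref{tri} with $t=\bar\tau^{-2}$. By Lemma \ref{lyap}, this
costs $O(1/\bar\tau)+\bar\tau^{C_q}T^{-c'}$. Now choose $\eta$ so small that all
these errors vanish, even after multiplication by $\bar\tau$. Let $A_\infty$
be a metric with eigenvalues $(q-1)^{\pm1/2}$. By Proposition \ref{micro} and
Lemma \ref{lyap}, the last term of \eqref{split} contributes, for both costs,
\begin{equation}\label{small}
\frac{\bar\tau}2E\fint d_*+u_\tau(T,0)\big(2\fe(A_\infty)+o(1)\big).
\end{equation}

\emph{Large scales.} Up to negligible errors,
\[
E\fint\sP\cdot\sH=-E\fint\Theta\,(\rho_{\bar n}^0-\rho_{\bar n}^1)
=E\fint\sP_1\cdot J_0-\sum_{n\ge1}E\fint\Theta_n\xi_n,
\]
because $E_n\Theta_n/r_n$ is negligible and $\|\rho_n^0-\rho_n^1\|_2\le C/r_n$.
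By \eqref{corr}, \eqref{ito} and Lemma \ref{lyap},
\[
-2\pi\sum_nK_nEB_n=u_\tau(T,0)\big(f_*(\infty)+o(1)\big).
\]
Also $\partial_\tau u^*=-u_\tau(\tau,\nabla u^*)$, so
\[
c_q^*(\sP)=u^*(\bar\tau,\sP)+\frac{\bar\tau}2d_*+O(\bar\tau^{C_q}\varrho_*^{q-3}).
\]
Sum \eqref{dual} using \eqref{sum} and \eqref{start}, and add \eqref{small}.
The terms in $d_*$ cancel. We find that $E\cC$ and $E\tilde\cC$ both equal
$E\mathsf U+o(T^{q/2-1})$, where
\[
\mathsf U=u(T,0)+u_\tau(T,0)\Big(\sQ+2\fe(A_\infty)-\frac{f_*(\infty)}{2\pi}\Big).
\]
Since $u(T,0)=\kappa_qT^{q/2}$, \eqref{Q} gives Theorem \ref{main} with
$\gamma_q=c_0+4\pi\fe(A_\infty)-f_*(\infty)$. For $q=2$ we have $h\equiv1$ and
$f_*\equiv0$, so \eqref{gamma} follows.

\emph{Fluctuations.} The comparison with $\mathsf U$ used the law of the first
generation only through upper bounds on moments and probabilities. It
therefore remains valid after conditioning on any events in $\F_1$ of
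probability at least $\frac12$. Choose the event on which
$E_1\tilde\cC-\mathsf U$ has its more likely sign. Together with the
unconditioned estimate, this gives $E|E_1\tilde\cC-\mathsf U|=o(T^{q/2-1})$.

Given $\F_1$, the points are Gaussian with covariance $r_1^2I$, and
$|\nabla\tilde c_q|^2\le T^C(1+\tilde c_q)$. The Gaussian Poincar\'e inequality
gives $E|\tilde\cC-E_1\tilde\cC|^2\le T^Cr_1^2/N$, which is negligible. As
$\tilde\cC\le\cC$, we obtain
\[
E|\cC-\mathsf U|=o(T^{q/2-1}).
\]
Insert \eqref{Q} into $\mathsf U$. The resulting expansion extends to all $N$.
Indeed, with $N'=\lfloor\sqrt N\rfloor^2$ the two sides of \eqref{mono} have
the same mean to this order, and each $\mathsf a_j$ changes by $o(1)$ in $L^2$
between $N'$ and $N$. The central limit theorem for finitely many
$\mathsf a_j$, followed by $j_0\to\infty$, proves Theorem \ref{law}.
\end{proof}

\subsection{The endpoint matching problem}
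Let $q=1$, so that $\tau u_\tau\asymp\sqrt\tau\js^{-3}$. Put
$J_{\ge n}=\nabla\Delta^{-1}(\mu-\nu-\rho_n^0+\rho_n^1)$. The next lemma
transports all the remaining noise at once.

\begin{lemma}\label{finish}
For each $n$ there are random stream functions $\Upsilon(z;x)$,
$|z|\le\tau^{14}$, such that $\sG=J_{\ge n}+\nabla_x^\perp\Upsilon$ satisfies
\[
E_n\big(|\Upsilon|+|\partial_z\Upsilon|+\Lambda r|\sG|\big)\le\tau^C(1+\Gamma_n)\Lambda r .
\]
At regular points, if $|y-z|_A=O^*(1)$, then
$E_n|y+\sG|\le|y|+C\tau u_\tau\js^{1/2}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} for $q=1$]
For either chain, set $\omega_0=1$, $\omega_{\bar n}=0$, and
\[
\omega_n=\omega_{n-1}\,\upsilon(|\sY_n|/\tau_n^{13})\,\upsilon(\Gamma_n)
\qquad(0<n<\bar n).
\]
We perform step $n$ only where $\omega_n>0$. Such points are regular, and
Proposition \ref{step} applies. Define the stopped expectation, at a fixed point $x$, by
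\[
\mathbf SF=\sum_nE(\omega_{n-1}-\omega_n)F_n=EF_1+\sum_nE\,\omega_n(F_{n+1}-F_n).
\]

\emph{Stopping is cheap.} By \eqref{ito} and \eqref{sum},
$E\omega_{n-1}(u_\tau)_n\le CT^{-1/2}$. Since $s^2h\to3$, we have
$\cG_1\js^{3/4}\le C-c\js^{3/4}$. Hence $a_n=E\omega_{n-1}(u_\tau\js^{3/4})_n$
obeys
\[
a_{n+1}\le(1-cK/\tau)a_n+CT^{-1/2}K/\tau .
\]
It follows that $a_n\le CT^{-1/2}$ and $E\omega_{n-1}\le\tau_n^CT^{-1/2}$. The
weight drops only if $s\ge\tau^{12}$, or $\Gamma_n>\frac12$, or $n=\bar n$. In
the first case $\tau\js^{1/2}\le\tau^{-2}\js^{3/4}$. The second case is covered
by the conditional form of \eqref{reg}. Therefore
\begin{equation}\label{stop}
\mathbf S(\tau u_\tau\js^{1/2})\le CT^{-1/2}.
\end{equation}
In particular $\mathbf SF_*=O(T^{-1/2})$. By \eqref{corr} and \eqref{ito},
\begin{equation}\label{loglog}
\sum_nK_nE\,\omega_nB_n=-\frac\lambda{2\pi}u_\tau(T,0)\log T+O(T^{-1/2}).
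\end{equation}
The errors in \eqref{prim} and \eqref{dual}, weighted by $\omega_n$, also sum
to $O(T^{-1/2})$. To see this, condition on $\F_{n-1}$ to bound $\sz_n$, and use
\eqref{sum}.

\emph{Derivatives of the weights.} By \eqref{sure},
$|\nabla\omega_n|\le C\sum_{j\le n}\omega_{j-1}/(\Lambda_j^2r_j)$. The
potentials of all steps $n\ge j$ have total size at most
$\tau_j^C\Lambda_jr_j$. So the terms in which a weight is differentiated are
bounded by
\begin{equation}\label{comm}
\sum_j\omega_{j-1}\tau_j^C/\Lambda_j\le\sum_n(\omega_{n-1}-\omega_n)\tau_n^{C'}/\Lambda_n .
\end{equation}
This holds surely for $\Theta_n,\Psi_n$, and in expectation for $\Upsilon$. The
mean of \eqref{comm} is $O(T^{-1/2})$.

\emph{Upper bound.} Use the primal chain, and let $\Upsilon_n,\sG_n$ be given by
Lemma \ref{finish} with $z=\sY_n(x)$. The field
\[
\sH=\nabla\Delta^{-1}(\mu-\nu)+\nabla^\perp\sum_n\big(\omega_n\Psi_n+(\omega_{n-1}-\omega_n)\Upsilon_n\big)
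\]
has divergence $\mu-\nu$, so $\cC\le\fint|\sH|$. Summation by parts shows that
$\sH=\sum_n(\omega_{n-1}-\omega_n)(\sX_n+\sG_n)$ up to $O(T^{-1/2})$ in $L^1$.
The errors are \eqref{comm}, $J_0-\tilde J_0$, and negligible multiples of
$\omega_{n-1}$. Since $|y|\le u$, Lemma \ref{finish}, \eqref{reg} and
\eqref{stop} give $E\cC\le\fint\mathbf Su+O(T^{-1/2})$. By \eqref{prim},
\eqref{start} and \eqref{loglog}, this is
\begin{equation}\label{end}
u(T,0)-\frac\lambda{2\pi}u_\tau(T,0)\log T+O(T^{-1/2}).
\end{equation}

\emph{Lower bound.} Use the dual chain and $\Theta=\sum_{n\ge0}\omega_n\Theta_n$.
Its gradient is $\sum_n(\omega_{n-1}-\omega_n)\sP_n$, up to an error of the form
\eqref{comm}. Where $\omega_{n-1}>0$, Lemma \ref{flow} gives
$1-|\sP_n|\ge c\tau_n^{-50}$. So $|\nabla\Theta|\le1$ if $\bar\tau$ is large,
and $\cC\ge L^{-2}\int\Theta\,d(\nu-\mu)$. The mean of the right side is
\[
E\fint\Big(\sP_1\cdot J_0-\sum_{n\ge1}\omega_n\Theta_n\xi_n
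-\sum_{n\ge1}\omega_n(E_n\Theta_n)\sum_{j<n}\xi_j\Big).
\]
The last sum contributes $O(T^{-1/2})$, since $E_n\Theta_n/r_n$ is negligible
and $E\omega_n|\xi_j|\le E\omega_j|\xi_j|\le CE\omega_j/r_{j+1}$. For the rest,
sum \eqref{dual}. By homogeneity $u^*(\tau,\nabla u)=-2\tau u_\tau$, so the
stopped value of $u^*$ is $O(T^{-1/2})$ by \eqref{stop}. We obtain \eqref{end}
again. Since $u(T,0)=u(1,0)\sqrt T$, the theorem follows.
\end{proof}

\appendix
\section{Proofs of Technical Results}\label{App}

\subsection{ODE Study}
\begin{proof}[Proof of Lemma \ref{flow}]
In the variable $s^2$, \eqref{ode} is a Briot--Bouquet equation with exponent
$-1$. So it has an analytic solution near zero. Let a dot denote $s\partial_s$.

For $q>1$, it is proved in \cite[Appendix A.2]{AGGT} that $h$ is global, lies
between $1$ and $\sqrt{q-1}$, and equals $\sqrt{q-1}+O(s^{-2})$. This gives the
expansion of $G$. If the derivatives of lower order are bounded, then
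$v=(s\partial_s)^jh$ solves $\dot v=-(2s^2h+O(1))v+O(s^2)$ for $s\ge1$. Hence it
is bounded too. Since $w=1-h^2-\dot h/h$, the function $s^2b$ is bounded with
all its dotted derivatives. Thus $f_*'=O(s^{-3})$. The same induction applies to
$v=sf_*'$, which solves
\begin{equation}\label{veq}
\dot v=(1-h^2-2(q-1)s^2/h)v+4s^2h(b-\lambda).
\end{equation}

For $q=1$ we have $w=s^2h$, and
\[
\dot h=h(1-w-h^2),\qquad\dot w=w(3-w-h^2).
\]
So $0<h<1$ and $0<w<3$ for all $s>0$. It follows that $w\to3$, and that all
dotted derivatives of $\log h$ are bounded. Also $s(\log\phi')'=h^2$ gives
$1-\phi'\asymp\js^{-4}$. As $\Phi$ is proportional to $\phi'$, the function
$h\Phi$ is integrable. By the choice of $\lambda$, $sf_*'$ is bounded, and
\eqref{veq} bounds its derivatives.

To see that $\lambda>0$, put $\bar\zeta=\zeta+\zeta^2/2\in(0,\frac32)$. Then
$4b=w(1-\bar\zeta)+2(1-h^2)\bar\zeta$. This is positive if $\bar\zeta\le1$.
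Otherwise $h<\frac15$, and $4b>-\frac32+\frac{48}{25}>0$.

For bounded $s$, the remaining claims follow from smoothness and scaling. For
$s\ge1$, let $y=(\rho,0)$ and use the coordinates $y'=(\rho(1+x_1),h\rho x_2)$,
with $h$ frozen at $y$. Their unit has $A$-length comparable to $1/\delta$. Near
$x=0$ we have $|y'|=\rho(1+x_1+h^2R(x))$, where all derivatives of $R$ are
bounded. The first radial derivative of $u$ is $d\rho/h$, and the $k$-th is
$O(dh\rho^{2-k})$ for $k\ge2$. So all $x$-derivatives of $u$ of order at least
two are $O(dh\rho^2)$. This proves \eqref{der} for $j=0$, and the comparability
claim. Time derivatives follow from \eqref{MA}, which is invariant under
unimodular maps. For test functions, apply the chain rule in the same
coordinates.
\end{proof}

\subsection{Estimates on a block}
Let $f=f_1+f_2$ be a kernel, evaluated at independent Gaussian points of
covariance at most $r^2I$ and total intensity $\rho$. By the inequalities of
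Bernstein and Poincar\'e, the centred sum has $L^p$ norm at most
\begin{equation}\label{bern}
Cp\Big(\sup|f|+\Big(\int|f_1|^2\rho+r^2\int|\nabla f_2|^2\rho\Big)^{1/2}\Big),
\end{equation}
with $C$ absolute. Given $\F_n$, we have
$\rho(x')\le C(1+\Gamma_n(x))(1+|x-x'|/r^2)$.

\begin{proof}[Proof of Lemma \ref{block}]
Let $x$ be regular. The kernels of the linear fields decay rapidly beyond
$\tau^C\Lambda r$. By Plancherel's theorem and \eqref{bern}, $H$ and $H^\pm$
have conditional $L^p$ norm at most $Cp\sqrt K$, in the metric $A$. For $\hat H$
and $\nabla\hat\varphi$, pass to coordinates in which $A$ is Euclidean. There
$\Pi_{\Lambda^3}\sff$ occupies $O(K)$ dyadic shells, and on each shell the Leray
projection has a kernel of bounded $L^1$ norm. So their norms are at most
$Cp^2K^2$. Derivatives in $A$ obey the same bounds. Gradients and potentials
acquire a factor $\tau^C$, times the largest frequency or the inverse of the
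smallest.

Divide each quantity in (1) by its stated bound, omitting the factor $O^*(1)$.
Add to the list $\nabla(H-H^+)$ divided by $\tau^C\Lambda^{-3}/r'$. Let
$\mathsf M(x')$ be the supremum of these ratios over $A$ and $\sC$, and put
\[
\mathsf N(x)=\sup_{x'}\mathsf M(x')\big(1+|x-x'|/(\Lambda^2r)\big)^{-2}.
\]
The product of the parameter set and a box of side $\Lambda^2r$ is covered by
$e^{CK}$ cells on which the rescaled derivatives obey the same moment bounds.
Sobolev's inequality with $p=K$, summed over cells and boxes, bounds the
conditional $L^K$ norm of $\mathsf N(x)$ by $CK^4$. Set
$\chi=\upsilon(\mathsf N/K^6)$. Then (1) holds, and Markov's inequality gives
the probability bound in (2). The gradient bound holds because $\log\mathsf N$
is $2/(\Lambda^2r)$-Lipschitz.

The frequencies discarded from $J_n$ below $2/(\Lambda r)$ have a kernel with
gradient $O((\Lambda r+|x|)^{-2})$. Those above $\Lambda/r'$ carry a factor
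$e^{-c\Lambda^2}$. Hence \eqref{bern} gives the rest of (2).

For (3), each quantity is linear or quadratic in $r\xi$, with rapidly decaying
kernels of $L^1$ norm at most $e^{CK}$. So it suffices to compare joint
cumulants of $r\xi$, up to polynomial weights in the distance from $x$ divided
by $r^2$. Those of order $j\ge3$ are $O(r^jr'^{2-2j})=O(e^{CK}/r)$. The
covariance of $\xi(x_1)$ and $\xi(x_2)$ is a sum of values $f(X_i^n)$ and
$f(Y_i^n)$, where
\[
|f|+r|\nabla f|\le Cr'^{-4}e^{-c|\cdot-x_1|^2/r^2}.
\]
By regularity, replacing the sum by $2\int f$ changes the covariance of $r\xi$
by $O(e^{CK}r^{-1/4})$. The integral is the periodized covariance of the
Gaussian model. Periodization costs $O(e^{-jK})$ for every $j$, since
$L\ge re^{\pi K}$. Finally, inserting $\chi$ costs at most $e^{CK}K^{-K/2}$, by
the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gauss}]
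Replacing $\tilde\xi$ by $\xi$ has a negligible effect. A frequency
$k=|k|e^{i\theta}$ in the new coordinates has original length
$|k|e^{\iota(\theta)}$, where
\[
\iota=\tfrac12\log(h\cos^2\theta+h^{-1}\sin^2\theta)
=\text{const}-\sum_{j\ge1}\frac{\zeta^j}j\cos2j\theta,\qquad\iota^2\le C\ell .
\]
Let $t=\pi^{-1}\log(r|k|e^\iota)$. The field $H$ is longitudinal, with scalar
spectral measure $\sigma(t)\,dt\,d\theta/2\pi$. Here $\int\sigma=K$, and
$\sigma-\mathbf 1_{[0,K]}$ decays exponentially away from $0$ and $K$. This
gives the covariance of $H$.

By Wick's formula, $E|(1-\Pi_{\Lambda^3})\sff_0|^2$ is at most $C|\sC|^2$ times
the product spectral measure of $\{|k_1+k_2|\le k_0\}$, where
$k_0=\tau^C\Lambda^3/r$. The region $|k_1|\le2k_0$ contributes $O(\ell^2)$. The
rest contributes at most $C\int_{2k_0}^\infty(k_0/k)^2dk/k\le C$.

For the last formula, write $k_1+k_2=|k_1+k_2|e^{i\theta}$ and
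$|k_2|/|k_1|=e^{-\pi v}$. Let $W$ be the autocorrelation of $\sigma$, and let
brackets denote the average over $\theta_1,\theta_2$. Wick's formula and
symmetry give
\[
E|\mathbb P\sff_0|^2=\Big\langle\int_0^\infty F\;
W\Big(v+\frac{\iota(\theta_1)-\iota(\theta_2)}\pi\Big)dv\Big\rangle,
\]
where $F=\sC[e^{i\theta_1},e^{i\theta_2},ie^{i\theta}]^2$, that is,
\[
F=\Big(\alpha\sin(\theta_1+\theta_2+\theta)-\beta\sin(\theta_1+\theta_2-\theta)
+2\beta\cos(\theta_2-\theta_1)\sin\theta\Big)^2 .
\]
We have $W(v)=K+O(1+|v|)$ and $\int_0^\infty W(v+t)\,dv=K^2/2-Kt+O(1+t^2)$.
Also $F=F_\infty+O(|\sC|^2e^{-\pi v})$, where $F_\infty$ is the value at
$\theta=\theta_1$.

Put $\rho=e^{-\pi v}$ and $\vartheta=\theta_2-\theta_1$. Then
$e^{2i(\theta-\theta_1)}=(1+\rho e^{i\vartheta})/(1+\rho e^{-i\vartheta})$. Its
mean is $1-\rho^2$, and its coefficient of $e^{2i\vartheta}$ vanishes. Averaging
first over simultaneous rotations, we get
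\[
\langle F\rangle=\frac{\alpha^2}2+\frac{\beta^2}2
\Big\langle1+4\cos^2\vartheta-2\re\big[(1+e^{-2i\vartheta})e^{2i(\theta-\theta_1)}\big]\Big\rangle
=\frac{\alpha^2+\beta^2}2+\beta^2\rho^2 .
\]
Thus $F-F_\infty$ contributes $K\beta^2/2\pi+O(\ell|\sC|^2)$. The averages of
$F_\infty-\langle F_\infty\rangle$ over $\theta_2$ and over $\theta_1$ are
$-\alpha\beta\cos4\theta_1$ and $\alpha\beta\cos2\theta_2$. Hence
\[
\big\langle F_\infty\,(\iota(\theta_1)-\iota(\theta_2))\big\rangle
=\alpha\beta(\zeta/2+\zeta^2/4),
\]
and the formula follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{finish}]
Suppose first that $s=|z|/\sqrt\tau\ge1$. Take the first axis along $z$, put
$t=s^{5/6}$, and use the coordinates $(x_1/t,tx_2)$ for points and vectors. In
these coordinates, fix a smooth probability density $\varsigma$ supported in
$[1,2]\times[-1,1]$, and set
$\mathsf K(x)=x\int_1^\infty\theta\,\varsigma(\theta x)\,d\theta$. Then
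$\mathsf K$ is integrable and compactly supported,
$\nabla\cdot\mathsf K=\delta_0-\varsigma$, and $|\mathsf K_2|\le\mathsf K_1$.

Write $\check f=f(-\cdot)$, $\sigma^0=\mu-\rho_n^0$ and
$\sigma^1=\nu-\rho_n^1$. In the same coordinates, put
\[
\sG'=\mathsf K*\sigma^0+\check{\mathsf K}*\sigma^1
+\nabla\Delta^{-1}(\varsigma*\sigma^0-\check\varsigma*\sigma^1).
\]
This field has mean zero and the divergence of $J_{\ge n}$. So, in the original
coordinates, $\sG'=J_{\ge n}+\nabla^\perp\Upsilon'$. Let
$\Upsilon=\Pi_{1/\Lambda}\Upsilon'$. The multipliers defining $\Upsilon'$ and
$\partial_z\Upsilon'$ are symbols of order $-2$, with constants $\tau^C$. The
variance bound in \eqref{bern} gives the stated estimates on $\Upsilon$ and
$\partial_z\Upsilon$. It also shows that $E_n|\sG-\sG'|$ is a negligible
multiple of $1+\Gamma_n$.

Write $\sG'=\mathsf K*\mu+\check{\mathsf K}*\nu+\mathsf F$. Splitting the
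kernel of $\mathsf F$ at distance $\Lambda r$ in \eqref{bern}, we find that
$\mathsf F_1/t$ and $t\mathsf F_2$, in the original coordinates, have
conditional $L^p$ norms at most $C\sqrt\tau(1+\Gamma_n)$. This gives the bound
on $E_n|\sG|$.

Now let $x$ be regular. Since $E_n\sG'=0$, it suffices to bound the mean of the
subadditive function $v\mapsto|v|-v_1$ at $y+\sG'$. The terms in $\mathsf K$
contribute at most $Ct^{-3}$. We have $y_1\ge|z|/2$ and $|y_2|\le\sqrt\tau/t$.
On $\{|\mathsf F_1|\le|z|/4\}$, the vector $y+\mathsf F$ therefore contributes
at most $C\tau/(t^2|z|)=C\sqrt\tau s^{-8/3}$. The complementary event has
probability $O(s^{-j})$ for every $j$. The total is at most $C\sqrt\tau s^{-5/2}$,
as required.

Finally, multiply $\Upsilon$ by $1-\upsilon(s/2)$. For $s\le2$ the claim only
requires $E_n|\sG|\le C\sqrt\tau$, which follows from the same estimates.
\end{proof}

\subsection{The cell problem}
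The passage through a stationary coupling follows \cite{HS,HW}. The return to
matchings confined to a square uses a reflection symmetry.

\begin{proof}[Proof of Lemma \ref{cell}]
Consider the perturbed lattices on $\Z^2$ with cost $\frac12|v|_A^2$. Let
$S^2e_S(A)$ be the expected optimal cost of matching the labels in an
$S\times S$ square. Subadditivity gives a limit $e(A,\tau)$. It is concave on
positive matrices, hence continuous. Define $e_S^k$ likewise with partial
matchings, where each unmatched source costs $k$. We claim that
\begin{equation}\label{DN}
\lim_{k\to\infty}\liminf_{S\to\infty}e_S^k(A)\ge e(A,\tau).
\end{equation}

The claim implies the lemma. Pass to a subsequence along which the law of
$(a,A)$ at a uniform point converges; $a$ is uniformly integrable. Tile all but
$O(LS)$ labels by squares, and freeze $a,A$ on each square using \eqref{tri}.
Match within the squares, and match each remaining label to itself. This gives
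$\cV^+\le E\fint a\,e_S(A)+o(1)$.

Conversely, $c^-\ge a\min(\frac12|v|_A^2,k)$ for large $N$. From any matching,
keep the pairs of cost below $k$ whose labels lie in one square. This
overcharges only the sources within $C\sqrt k$ of a target from another square.
Their expected fraction tends to zero as $S\to\infty$. Let $N$, then $S$, then
$k$ tend to infinity, and apply Fatou's lemma and \eqref{DN}. The argument is
the same for a rotated lattice.

To prove \eqref{DN}, take optimal partial matchings along a sequence
$k,S\to\infty$ that realizes its left side. Centre them at a uniform label and
pass to a limit in law, jointly with the perturbations. The unmatched fraction
is $O(1/k)$, and second moments of displacements are bounded. So the limit is a
stationary perfect matching, whose cost is at most the left side of \eqref{DN}.
Condition it on the perturbations, and average it with its image under
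$x\mapsto-x$. We get a doubly stochastic matrix $\pi_{z,z'}$ with the same cost.
It is a translation-covariant function of the perturbations, and
\[
E\pi_{0,v}=E\pi_{v,0},\qquad\sum_v|v|^2E\pi_{0,v}<\infty .
\]

Let $\theta\in C_c^\infty((0,1)^2;[0,1])$, $\theta_z=\theta(z/S)$ and $0<t<1$.
The matrix $(1-t)\min(\theta_z,\theta_{z'})\pi_{z,z'}$ is supported in the
square. Its row and column deficits $\sigma_z,\sigma_z'$ are at least $t$, and
\[
\sigma_z-\sigma_z'=(1-t)\sum_v(\theta_z-\theta_{z+v})_+(\pi_{z,z+v}-\pi_{z+v,z}).
\]
View $S(\sigma-\sigma')$ as a step function on the unit square. It is bounded in
mean square. Up to $o(1)$ in mean square, we may replace
$S(\theta_z-\theta_{z+v})_+$ by $(-\nabla\theta(z/S)\cdot v)_+$. The result has
mean zero, by the symmetry of $E\pi$. By the mean ergodic theorem, its integral
against each fixed smooth function tends to zero in $L^2$. Since $L^2$ embeds
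compactly in the Neumann space $H^{-1}$, the $H^{-1}$ norm of $S(\sigma-\sigma')$
tends to zero in mean square.

After rescaling, Lemma \ref{flux}(1) transports the step density $\sigma$ to
$\sigma'$ at expected quadratic cost $o(S^2)$. The expected average deficit
tends to $\kappa=1-(1-t)\int\theta$. Passing from unit cells to the perturbed
points adds at most $C_\tau\sqrt\kappa\,S^2$. We have thus completed the matrix
to a doubly stochastic one on the square. By Birkhoff's theorem, $e(A,\tau)$ is
at most the cost of $\pi$ plus $C_\tau\sqrt\kappa$. Letting $\kappa\to0$ proves
\eqref{DN}.
\end{proof}

\end{document}
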